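\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand\C{\mathbb C}
\newcommand\K{\mathbb K}
\newcommand\cO{\mathcal O}
\newcommand\cN{\mathcal N}
\newcommand\cF{\mathcal F}
\newcommand\cM{\mathcal M}
\newcommand\cR{\mathcal R}
\newcommand\cU{\mathcal U}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Nash resolution of complex surface germs]{A polylogarithmic bound for the Nash resolution of complex surface germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a normal complex surface singularity is resolved by $O(\log^3(c+2))$ normalized Nash transforms, where $c$ is the number of exceptional curves minus $K^2$ on its minimal resolution. The length of the Nash resolution is thus bounded explicitly by the topology, and it is polylogarithmic in the Milnor number for hypersurfaces. For sandwiched singularities we obtain an optimal logarithmic bound. The main ingredient is an estimate on Mather discrepancies that improves itself at each step. The argument also gives a new proof of Spivakovsky's theorem.
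\end{abstract}

\maketitle

\section{Introduction}

Two classical procedures resolve a normal complex surface singularity $(X,0)$. Zariski's iterates normalized blowups of points \cite{Zar}. The other iterates normalized Nash transforms, and it terminates by a theorem of Spivakovsky \cite{Spi} that builds on work of Gonz\'alez-Sprinberg \cite{GS} and Hironaka \cite{Hir}. Motivated by a duality between the two suggested by L\^e \cite{Le}, Belotto da Silva, Fantini, N\'emethi and Pichon showed that the topology of $(X,0)$ allows only finitely many combinatorial types for the first step of each procedure \cite{BFNP}. We study the second procedure as a whole. Our main result says that it is always very short, which is not true of Zariski's.

Let $N(X,0)$ be the number of normalized Nash transforms needed to resolve $(X,0)$. Let $Y\to X$ be the minimal resolution, $\rho$ its number of exceptional curves, and $K^2\leq0$ the self-intersection of its numerical canonical cycle. Put
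\[
c=\rho-K^2,
\]
and let $\ell\leq c$ be the largest number of curves in a connected configuration of smooth rational $(-2)$-curves of $Y$. By \cite{Neu}, both numbers depend only on the topological type of $(X,0)$.

\begin{mainthm}\label{A}
There is an absolute constant $C$ such that every normal complex surface singularity satisfies
\[
N(X,0)\leq C\,\log^2(c+1)\,\log(\ell+2).
\]
\end{mainthm}

For comparison, the singularity $A_{2^k-1}$ has $c=2^k-1$. It needs $2^{k-1}$ point blowups and exactly $k$ Nash transforms. Theorem~\ref{A} is therefore optimal up to the power of the logarithm. We do not know whether a single logarithm suffices in general.

\begin{maincor}\label{B}
An isolated surface singularity in $\C^3$ with Milnor number $\mu$ is resolved by $O(\log^3(\mu+1))$ normalized Nash transforms. A normal surface of degree $d$ in $\mathbb P^3$ is resolved by $O(\log^3d)$ of them.
\end{maincor}

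The proof also extends the finiteness in \cite{BFNP} from the first Nash transform to all of them.

\begin{maincor}\label{Cc}
Among normal surface singularities with a given link, only finitely many weighted dual graphs occur for the minimal good resolution that factors through the Nash resolution.
\end{maincor}

For sandwiched singularities we obtain the exact order of growth.

\begin{mainthm}\label{D}
Let $I\subset\C\{x,y\}$ be an ideal of finite colength and multiplicity $e$. The normalized blowup of $I$ is resolved by at most $C\log(e+1)$ normalized Nash transforms, where $C$ is an absolute constant.
\end{mainthm}

To our knowledge, explicit bounds were available only in special cases. Grigoriev and Milman proved a logarithmic bound for toric surfaces \cite{GM} (see also \cite{ALPPT}), and Spivakovsky described the Nash transform of a minimal singularity explicitly \cite{Spi}. In dimension four and higher the procedure need not terminate \cite{CDLL}.

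We follow the outline of Hironaka and Spivakovsky, passing first to sandwiched singularities and then to simpler ones, but we use neither of their theorems. As in \cite{BFNP}, we produce functions by a vanishing theorem and control the Mather discrepancies of \cite{dFEI}. The new observation is that such control improves itself. Let $\omega$ generate the pullback of the K\"ahler $2$-forms at a point of the Nash transform. A bound on its zeros tells us which $m$-canonical forms $\sigma$ on $Y$ give holomorphic functions $\sigma/\omega^m$. The Jacobians of these functions are K\"ahler forms on the new surface, and they improve the bound by a factor close to $2m/(2m+1)$.

\begin{center}$\diamond$\end{center}

Section~\ref{s:decay} iterates this estimate until the surface dominates a Du Val singularity, and Section~\ref{s:growth} bounds the curves created meanwhile. From then on our germs correspond to domains of a non-archimedean line, in the valuative spirit of \cite{FJ,BFP}. Section~\ref{s:line} shows that each Nash transform halves the distance to the boundary of such a domain. Section~\ref{s:base}, which takes the place of Spivakovsky's analysis of polar curves on sandwiched singularities, shows that no new characteristic exponent appears. The proofs are completed in Section~\ref{s:proof}.

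\section{Preliminaries on Mather discrepancies}\label{s:prelim}

In this section we fix notation and recall the vanishing theorem that we need. The letter $C$ always denotes an absolute constant, which may change from line to line.

Let $X=X_0\leftarrow X_1\leftarrow\cdots$ be the sequence of normalized Nash transforms. Fix singular points $\xi_0=0,\xi_1,\dots,\xi_n$, with $\xi_{i+1}\in X_{i+1}$ lying over $\xi_i$. Our task is to bound $n$, so we may always assume that the points we mention exist.

Let $\cO_i$ be the local ring at $\xi_i$, and let $U_i$ be the set of prime divisors over $X$ centered at $\xi_i$. Thus $U_{i+1}\subset U_i$. On any other normal model, the centers of the elements of $U_i$ form a connected set. If this set is a point $p$, then $X_i$ maps holomorphically to that model near $\xi_i$, and we say that $\xi_i$ \emph{dominates} $p$.

If a divisor $F$ is centered on a smooth model $S$, its \emph{chain} is the sequence of points $q$ blown up to create it. Its discrepancy is $k_S(F)=\sum_q m_q(F)$, where the $m_q(F)$ are the multiplicities of a curvette of $F$. We write $F(Z)$ for the order along $F$ of a divisor or an ideal $Z$.

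Let $\cN_i$ be the module generated by the forms $df\wedge dg$ with $f,g\in\cO_i$. The \emph{Mather discrepancy} $\hat k_i(F)$ of $F\in U_i$ is the order of $\cN_i$ along $F$. We have $\hat k_i(F)\geq1$, and $\hat k_{i+1}\leq\hat k_i$ on $U_{i+1}$. The curves of $X_{i+1}$ over $\xi_i$ are the \emph{Nash divisors} at $\xi_i$. They are the dicritical divisors of $\cN_i$, that is, of the family of polar curves.

Choose a form $\omega_i=df\wedge dg$ that generates $\cN_i\cO_{i+1}$. Near $\xi_{i+1}$ it vanishes only along Nash divisors. It has order $\hat k_i(F)$ along those through $\xi_{i+1}$, and along every $F\in U_{i+1}$.

Let $f_0,f_1,f_2\in\cO_i$ be such that $f_1/f_0$ and $f_2/f_0$ are coordinates at a point $p$ of a smooth model $S$. The identity
\[
f_0\,df_1\wedge df_2-f_1\,df_0\wedge df_2+f_2\,df_0\wedge df_1=f_0^3\,d(f_1/f_0)\wedge d(f_2/f_0)
\]
shows that every $F\in U_i$ centered at $p$ satisfies
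\begin{equation}\label{jac}
\hat k_i(F)\leq k_S(F)+2\ord_Ff_0 .
\end{equation}

We use the local vanishing theorem \cite{Sak}, \cite[Theorem 10.4]{Kol}. It states that on a resolution $S$ of a normal surface germ, $H^1(S,L)=0$ whenever $L-K_S\equiv D+\Delta$, with $D$ nef and $\Delta$ exceptional with coefficients in $[0,1)$. No normal crossing hypothesis is needed, and real coefficients are allowed by perturbation.

\begin{lemma}\label{jets}
Let $Z$ be an exceptional $\mathbb R$-divisor on $S$, let $m\geq0$ be an integer, and put $D=(m-1)K_S-Z$. If $D\cdot E\geq(k+2)\mult_pE$ for every exceptional curve $E$, then the sections of $mK_S-\lfloor Z\rfloor$ generate $k$-jets at $p$.
\end{lemma}

\begin{proof}
Let $\pi$ be the blowup of $p$, with exceptional curve $F$. Then $\pi^*D-(k+2)F$ is nef. Vanishing gives $H^1\big(\mathfrak m_p^{\,j}(mK_S-\lfloor Z\rfloor)\big)=0$ for $j=k+1+\lfloor\mult_p(Z-\lfloor Z\rfloor)\rfloor$.
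\end{proof}

\section{Bound on Mather discrepancies}\label{s:decay}

The goal of this section is the following effective reduction to Du Val singularities.

\begin{proposition}\label{duval}
For some $i\leq C\log^2(c+1)\log(\ell+2)$, the point $\xi_i$ dominates either a point of $Y$, or a singularity of type $A$ or $D$ obtained by contracting $(-2)$-curves of $Y$.
\end{proposition}

Let $E_v$ be the exceptional curves of $Y$. Put $K=K_Y$ and $b_v=-E_v^2$, and let $\Phi\geq0$ be the cycle with $\Phi\equiv-K$. If $E_v$ is not a $(-2)$-curve, adjunction gives
\begin{equation}\label{adj}
K\cdot E_v\geq1,\qquad b_v\leq3K\cdot E_v,\qquad \mult_pE_v\leq2K\cdot E_v .
\end{equation}
Since $K$ is trivial on the $(-2)$-curves, we first perturb it.

\begin{lemma}\label{beta}
There is an effective $\mathbb R$-divisor $\beta=\sum\beta_wE_w$, supported on the $(-2)$-curves, with the following properties.
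\begin{enumerate}
\item If $E_v$ is not a $(-2)$-curve, then $\beta\cdot E_v\leq\frac14K\cdot E_v$.
\item If $E_w$ is a $(-2)$-curve, then $1/C\leq\beta_w\leq\ell$ and $-\beta\cdot E_w\geq1/(C\ell^2)$. If moreover $\beta_w<2$, then $-\beta\cdot E_w\geq1/C$. On configurations of type $E$ we have $\beta_w<1$.
\item Given a $(-2)$-curve $E_w$ and $0<\epsilon\leq1$, there is a divisor $\beta'$ with $\beta\leq\beta'\leq(1+\epsilon)\beta$, of nonpositive degree on all $(-2)$-curves, such that $-\beta'\cdot E_w\geq C^{-1}\sqrt{\epsilon/\log(\ell+2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa=1/\log(\ell+8)$ and $\varphi(d)=(d^{1-\kappa}+d^{1/2})/48$. On a maximal configuration of type $A_k$, give the $j$-th curve the coefficient $\varphi(d)$, where $d=\min(j,k+1-j)$. On one of type $D_k$, fold the divisor just defined on $A_{2k-3}$, giving half of the central coefficient to each of the two short leaves. On one of type $E$, take a small fixed divisor of negative degree on every curve.

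In types $A$ and $D$, the concavity of $\varphi$ gives
\[
-\beta\cdot E_w\geq(\kappa/d+d^{-3/2})/C,\qquad \beta_w\geq d/C,
\]
and (ii) follows. Let $(g_{ww'})$ be minus the inverse of the intersection matrix of the $(-2)$-curves. By inspection $\beta_w\leq g_{ww}/12$. Negative definiteness gives $\sum_wg_{ww}\,E_w\cdot E_v<b_v$, so (i) follows from \eqref{adj}.

For (iii) in type $A$, view $\beta$ as a concave function on the string, vanishing at $0$ and $k+1$. Let $\beta'$ be its least concave majorant with value $(1+\epsilon)\beta_w$ at $w$, and put $b=-\beta'\cdot E_w$. Let $J$ be the maximal interval around $w$ on which $\beta'>\beta$. On $J$ the function $\beta'$ bends only at $w$, so $\sum_{u\in J}(-\beta\cdot E_u)\leq b$. The difference $\beta'-\beta$ decreases from $\epsilon\beta_w$ with slopes of size at most $b$. Hence $J$ contains at least $\epsilon\beta_w/b$ vertices on the side of the nearer end, counting $w$. Each contributes at least $\kappa/(Cd)$ to the sum, so $b^2\geq\epsilon\kappa/C$. In type $D$, average this construction with its mirror image. In type $E$, take $\beta'=\beta$.
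\end{proof}

Put $\Theta=C(\ell+1)^2(\Phi+\beta)$, with $C$ so large that $-\Theta\cdot E_v\geq7K\cdot E_v+3$ for all $v$. Its coefficients satisfy
\begin{equation}\label{theta}
1\leq\Theta_v\leq(c+1)^C .
\end{equation}
The lower bound holds because $-\Theta\cdot E_v\geq b_v$. For the upper bound, use $\sum\Phi_v\,K\cdot E_v=-K^2\leq c$. This bounds $\Phi_v$ when $K\cdot E_v>0$. On a $(-2)$-curve, Lemma~\ref{beta}(i) and (ii) give
\[
\Phi_w=\sum_{v,w'}g_{ww'}(E_{w'}\cdot E_v)\Phi_v\leq C\ell c,
\]
where $v$ runs over the curves with $K\cdot E_v>0$.

A connected set $\Gamma$ of exceptional curves of $Y$ \emph{carries} $\xi_i$ if every $F\in U_i$ is centered in their union. Then $\xi_i$ dominates the point obtained by contracting $\Gamma$. Unless $\xi_i$ dominates a point of $Y$, the curves of $Y$ that belong to $U_i$ form such a set.

Given $\Gamma$, we work near its union and drop all other components from our divisors. Dropping components of an effective divisor can only lower its degree on the curves of $\Gamma$. We write
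\[
H_i=\hat k_i-k_Y,\qquad \Psi_\tau=\tau\Theta+\beta\quad(\tau>0),
\]
and $H_i\leq Z$ means that $H_i(F)\leq F(Z)$ for all $F\in U_i$. Lemma~\ref{jets} with $m=0$ and $Z=\Theta$, together with \eqref{jac}, shows that
\begin{equation}\label{start}
H_i\leq2\Theta\leq\Psi_2\quad\text{whenever $\Gamma$ carries $\xi_i$.}
\end{equation}
In the next three lemmas, $\Gamma$ carries $\xi_i$.

\begin{lemma}\label{key}
Let $m\geq1$, and let $Z\geq0$ be an integral divisor with $mH_i\leq Z$. Then $\sigma/\omega_i^m\in\cO_{i+1}$ for every section $\sigma$ of $mK-Z$. If $Z'\geq Z$ and the sections of $mK-Z'$ generate $1$-jets at $p$, then
\[
(2m+1)H_{i+1}(F)\leq2F(Z')
\]
for every $F\in U_{i+1}$ centered at $p$.
\end{lemma}

\begin{proof}
Along a Nash divisor $F$ through $\xi_{i+1}$, the form $\sigma$ has order at least $mk_Y(F)+F(Z)\geq m\hat k_i(F)$. Along any other curve through $\xi_{i+1}$, it is regular and $\omega_i$ does not vanish. Normality gives the first claim.

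Now choose sections $\sigma_0,\sigma_1,\sigma_2$ of $mK-Z'$ such that $\sigma_0$ generates at $p$ and the two ratios are coordinates. The function $\sigma_0/\omega_i^m$ has order $F(Z')-mH_i(F)$ along $F$. By \eqref{jac}, $H_{i+1}(F)\leq2F(Z')-2mH_i(F)$, and we conclude since $H_{i+1}\leq H_i$.
\end{proof}

\begin{lemma}\label{clean}
There is an absolute constant $0<\delta<1$ with the following property. If $H_i\leq\Psi_\tau$ and all coefficients of $\Psi_\tau$ on $\Gamma$ are at least $1$, then no curve of $\Gamma$ with coefficient less than $1+\delta$ belongs to $U_{i+2}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{beta} there is an absolute integer $m$ such that $(m-1)K-(m+1)\Psi_\tau$ is nef, with degree at least $4$ on every curve whose coefficient in $\Psi_\tau$ is less than $2$. Put $\delta=1/(m+1)$ and $Z=\lfloor(m+1)\Psi_\tau\rfloor\geq m\Psi_\tau$.

Suppose that $E_w\in U_{i+2}$ has coefficient less than $1+\delta$. Then $\hat k_i(E_w)=\hat k_{i+1}(E_w)=1$ and $Z_w=m+1$. Take coordinates $(u,y)$ at a general point of $E_w=\{u=0\}$. Lemmas~\ref{jets} and~\ref{key} give three functions $f_j=u\phi_j(y)+O(u^2)$ in $\cO_{i+1}$, with $\phi_j/\phi_0=y^j+O(y^3)$ for $j=1,2$.

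Both forms $df_0\wedge df_j$ have order $1$ along $E_w$, so both are unit multiples of $\omega_{i+1}$ in $\cO_{i+2}$. Their ratio is therefore constant on $E_w$. But it equals $2y+O(y^2)$.
\end{proof}

\begin{lemma}\label{decay}
There is an absolute integer $T$ with the following property. If $H_i\leq\Psi_\tau$ and all coefficients of $\Psi_\tau$ on $\Gamma$ are at least $1+\delta/2$, then $H_{i+T}\leq\Psi_{\theta\tau}$, where $\theta=1-1/(C\log(\ell+2))$.
\end{lemma}

\begin{proof}
Write $\Psi=\Psi_\tau$ and choose $T$ with $2^{-T}\leq\delta/16$. Let $m$ be a large absolute multiple of $\lceil\log(\ell+2)\rceil$, and put
\[
\lambda_k=m+1-\frac\delta4+\frac{k\delta}{8T},\qquad m_k=2^k(m+1)-1 .
\]
We prove by induction on $k\leq T$ that
\begin{equation}\label{ind}
m_kH_{i+k}\leq2^k\lfloor\lambda_k\Psi\rfloor .
\end{equation}
The case $k=0$ holds because $(1-\delta/4)(1+\delta/2)\geq1$.

Assume \eqref{ind} for some $k<T$, and fix a point $p$ of $\Gamma$. At most two $(-2)$-curves pass through $p$. Let $\beta^p$ be the average of the corresponding divisors of Lemma~\ref{beta}(iii) for $\epsilon=\delta/(8T(m+1))$, or $\beta^p=\beta$ if there is none. Put $Z=\lambda_k(\tau\Theta+\beta^p)$, so that $\lambda_k\Psi\leq Z\leq\lambda_{k+1}\Psi$.

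The divisor $(m-1)K-Z$ is nef. It has degree at least $6K\cdot E_v$ on the curves with $K\cdot E_v>0$. On the $(-2)$-curves through $p$ it has degree at least $C^{-1}\sqrt{m/\log(\ell+2)}\geq3$. By Lemma~\ref{jets} and \eqref{adj}, both $mK-\lfloor Z\rfloor$ and $(m+1)K-\lfloor Z\rfloor$ generate $1$-jets at $p$. Multiplying a section of the first by $2^k-1$ sections of the second, so does $m_kK-2^k\lfloor Z\rfloor$. Since $m_{k+1}=2m_k+1$, Lemma~\ref{key} gives \eqref{ind} for $k+1$.

For $k=T$ we obtain $H_{i+T}\leq\frac{m+1-\delta/8}{m+1-\delta/16}\,\Psi$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{duval}]
Put $\tau_k=2\big(\frac{1+\delta/2}{1+\delta}\big)^k$. Suppose that $\xi_i$ is carried by a set $\Gamma$ on which the coefficients of $\Psi_{\tau_k}$ are at least $1+\delta/2$. By \eqref{theta} this holds for $i=k=0$.

Start from \eqref{start} and apply Lemma~\ref{decay} repeatedly. After $C(k+1)\log(\ell+2)$ steps we have $H\leq\Psi_{\tau_k}$. Two steps later, by Lemma~\ref{clean}, every curve of $Y$ still centered at our point has coefficient at least $1+\delta$ in $\Psi_{\tau_k}$, hence at least $1+\delta/2$ in $\Psi_{\tau_{k+1}}$. If there is no such curve, we are done. Otherwise these curves form a new set $\Gamma$, and we start again from \eqref{start}, with $k+1$ in place of $k$.

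By \eqref{theta}, all coefficients of $\tau_k\Theta$ are less than $\delta/2$ for some $k\leq C\log(c+1)$. Then $\beta>1$ on $\Gamma$, so $\Gamma$ is a configuration of $(-2)$-curves of type $A$ or $D$.
\end{proof}

\section{Bounding the Nash divisors}\label{s:growth}

In this section we show that the complexity of the Nash divisors grows at most exponentially with the number of steps.

\begin{proposition}\label{growth}
The number of Nash divisors at $\xi_i$, and the discrepancy $k_Y(F)$ of each of them, are at most $C^i(c+1)^C$.
\end{proposition}

\begin{proof}
Let $Y_0$ be the minimal good resolution of $X$. Let $Y_{i+1}\to Y_i$ be the minimal sequence of blowups over $\xi_i$ that makes $\cN_i$ invertible. Write $t(F)=F(\Theta)\geq1$.

We have $\sum K\cdot E_v\leq3c$, since $\Phi_v\geq1/3$ when $K\cdot E_v>0$. By adjunction, the curve $\bigcup E_v$ has total $\delta$-invariant $O(c)$. So $Y_0\to Y$ consists of $O(c)$ blowups. The multiplicities of a curvette of a new curve are bounded by those of $\bigcup E_v$ at the points of its chain. Hence the number of curves of $Y_0$, their genera, and their values of $t$ and $k_Y$ are all at most $(c+1)^C$.

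\emph{Discrepancies.} Let $D_i$ be the maximum of $k_Y/t$ over the curves of $Y_i$. Let $F$ be a new curve of $Y_{i+1}$. All points of its chain over $Y_i$ are base points of the residual ideal $I$ of $\cN_i$, so $F(I)\geq k_{Y_i}(F)$. With \eqref{start} this gives
\[
2k_{Y_i}(F)\leq\hat k_i(F)\leq k_Y(F)+2t(F)\leq k_{Y_i}(F)+(D_i+2)t(F).
\]
Thus $D_{i+1}\leq2D_i+2$. It remains to bound the sum $P_i$ of $t(F)$ over the Nash divisors at $\xi_i$.

\emph{Multiplicities.} Call a curve of $Y_i$ \emph{special} if it comes from $Y_0$, is an earlier Nash divisor, or has valency different from $2$. Put
\[
S_i=\sum_{w\text{ special}}t(w)\big(\val(w)+2g(w)+1\big).
\]
Blowing up the chain of a Nash divisor $F$ increases this sum by at most $Ct(F)$. Indeed, apart from $F$ and the start of the chain, the increase comes from the satellite points followed by a free point, and $t$ at least doubles from one of these to the next. Hence $S_{i+1}\leq S_i+CP_i$. We finish by proving
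\begin{equation}\label{Pi}
P_i\leq CS_i+(c+1)^C .
\end{equation}

Let $\mathcal C$ be the set of curves of $Y_i$ over $\xi_i$. Call the other exceptional curves that meet them \emph{boundary curves}; they are special. On $\mathcal C$, let $G_w$ be the cycle with $G_w\cdot E_{w'}=-\delta_{ww'}$, and let $\Phi_i\equiv-K_{Y_i}$. The part of the pullback of $\Theta$ supported on $\mathcal C$ is $\Theta'=\sum\lambda_wG_w$, where
\[
\lambda_w=-\Theta\cdot E_w+\sum_{B\text{ boundary}}t(B)\,B\cdot E_w\geq0 .
\]
In particular $\sum\lambda_w\leq S_i+(c+1)^C$.

On $Y_{i+1}$ we have $\cN_i\equiv-Z_i$, where $Z_i$ has coefficients $\hat k_i(F)-k_{Y_i}(F)+F(\Phi_i)$. This line bundle is nef and has positive degree on the Nash divisors. Apply Lemma~\ref{jets} with $m=0$ and $Z=\Phi_i+3G_w$, and then \eqref{jac}. We get $Z_i(F)\leq F(3\Phi_i+6G_w)$ whenever $F$ is centered at a point lying on $E_w$ and on no other curve of $\mathcal C$. The same bound follows for $F=E_w$.

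Now pair $Z_i$ with the part of $\Theta$ lying over $\xi_i$ on $Y_{i+1}$. That part has nonzero degree only on curves of $Y$ and on neighbors of boundary curves. Such a neighbor is either a curve $E_w$ of $\mathcal C$, or a curve $F$ over $B\cap E_w$ with $F(E_w)=1$. Therefore
\[
P_i\leq\sum_w\lambda_w\big(3\Phi_i(E_w)+6G_w(E_w)\big)\leq3K_{Y_i}\cdot\Theta'+6\sum_{\lambda_w>0}t(w),
\]
where $Z(E_w)$ denotes the coefficient of $E_w$ in $Z$. By adjunction,
\[
K_{Y_i}\cdot\Theta'=\sum\lambda_w+\sum t(w)\big(2g(w)-2+\val_{\mathcal C}(w)\big)\leq\sum\lambda_w+S_i .
\]
Nonspecial curves have self-intersection at most $-2$, by minimality. So $t$ is convex along each string of them, and is bounded there by its values at the two special ends. Each string contains at most two curves with $\lambda_w>0$. Hence $\sum_{\lambda_w>0}t(w)\leq CS_i$, which proves \eqref{Pi}.
\end{proof}

\section{Nash transforms and domains of the line}\label{s:line}

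In this section we assume that $\xi_i$ dominates a point of a normal model of $\mathbb P^1$ over $\C[[x]]$, and we estimate how fast a given divisor leaves $U_i$.

Put $\K=\C((x))$. Consider the Berkovich line over its completed algebraic closure, with valuations normalized by $v(x)=1$ and the usual metric. We write $(y_0,q)$ for the boundary point of the disc $v(y-y_0)\geq q$.

The points specializing to $\xi_i$ form a Galois-stable open set $V_i$. Each component of $V_i$ is the complement of finitely many disjoint closed discs, its \emph{holes}. The boundary points of the holes correspond to the components of $x=0$ through $\xi_i$. The orbits of type $2$ points of $V_i$ correspond to the elements of $U_i$.

We use two standard facts.
\begin{enumerate}
\item The completion of $\cO_i$, again denoted $\cO_i$, is the ring of invariant analytic functions on $V_i$ bounded by $1$ \cite[Theorem 7.4.1]{dJ}.
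\item On a component, such a function is the sum of a constant and of principal parts at the holes, all bounded by $1$. This is the Mittag-Leffler decomposition \cite[\S2.2]{FvdP}.
\end{enumerate}

Two cases will occur. If $\xi_i$ dominates a smooth point with coordinates $(x,y)$, then $V_i$ lies in the open unit disc. The second case is the singularity $D_k$. It is obtained from $\mathbb P^1$ over $\C[[x]]$ by blowing up a point, then the node, then $k-2$ successive free points, and contracting all curves but the last. Its two holes are $v(y\mp\sqrt x)\geq(k-1)/2$. The trivalent vertex of its graph is the point $(0,1/2)$, which we call the \emph{fork}.

Let $d_i(w)$ be the distance from $w$ to the complement of $V_i$. If $w$ corresponds to $F\in U_i$, put $a_i(w)=(\hat k_i(F)+1)/F(x)$.

For each hole at distance $d$ from $w$ there is a M\"obius function $g$, bounded by $1$ on the component, with $w(g)=d$ and with nonconstant reduction at $w$ whose pole points towards the hole. We call $g$ a \emph{kernel}. It is defined over some field $\C((x^{1/e}))$. Extending it by zero and decomposing under the Galois group gives
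\begin{equation}\label{gal}
g=\sum_{0\leq j<e}x^{-j/e}g_j,\qquad g_j\in\cO_i .
\end{equation}

\begin{lemma}\label{dist}
We have $d_i\leq a_i\leq d_i+2$.
\end{lemma}

\begin{proof}
At $w=(y_0,q)$ put $\zeta=(y-y_0)/x^q$, and write $df=\alpha\dlog x+\alpha'd\zeta$ for $f\in\cO_i$. Then $w(\alpha)\geq0$. The Mittag-Leffler decomposition gives $w(\alpha')\geq d_i(w)$. This proves the lower bound. For the upper bound, use $dx\wedge dg_j$, where $g_j$ is a suitable term of \eqref{gal} for the kernel of a nearest hole.
\end{proof}

Fix a segment $\gamma$ whose two ends lie outside $V_i$, and put $M_j=\max_\gamma d_j$ for $j\geq i$.

\begin{lemma}\label{half}
We have $M_{i+1}\leq M_i/2+3$.
\end{lemma}

\begin{proof}
Let $w$ be a local maximum of $d_i$ on $\gamma$. We claim that $d_{i+1}(w)\leq6$. Suppose instead that $V_{i+1}$ contains the closed ball of radius $6$ about $w$. On this ball $a_i$ is the valuation of a nowhere vanishing relative $1$-form, up to a constant. So it has integer slopes, and at each type $2$ point the outgoing slopes satisfy
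\begin{equation}\label{slopes}
\sum(\text{slope}-1)=-2 .
\end{equation}

The point $w$ has nearest holes in two different directions. On the segment joining them, Lemma~\ref{dist} shows that $a_i$ is smaller at distance $3$ on either side of $w$ than at $w$. Hence $a_i$ has a concave break at some point $w'$ in between. By \eqref{slopes}, some other direction at $w'$ has slope at least $2$. By \eqref{slopes} again, it continues into a path of length $3$ on which all slopes are at least $2$. At the end of this path $a_i\geq d_i(w')+6$, whereas Lemma~\ref{dist} gives $a_i\leq d_i(w')+5$. This proves the claim.

The function $d_i$ has slopes $\pm1$ on $\gamma\cap V_i$. From any point $w''$ of this set, go uphill to a local maximum $w$. Then
\[
d_{i+1}(w'')\leq\min\big(d_i(w''),\,d_i(w)-d_i(w'')+6\big)\leq M_i/2+3.\qedhere
\]
\end{proof}

The next proof adapts Hironaka's use of derivations \cite{Hir}.

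\begin{lemma}\label{remove}
Suppose that $M_i\leq7$, and let $w\in\gamma$. Assume that $w$ corresponds to a divisor $F$ with $F(x)=1$, or that $w$ is the fork and $\gamma$ joins the two holes of $D_k$. Then $w\notin V_{i+C}$.
\end{lemma}

\begin{proof}
Suppose that $w$ survives for many steps. Each of the two directions of $\gamma$ at $w$ contains a hole at distance at most $22$. The numbers $a_j(w)$ are nonincreasing half-integers in $[1,9]$. So they have a constant value $a$ for $j_0\leq j\leq j_0+T$, where $T$ is as large an absolute constant as we wish.

Put $\omega=\omega_{j_0}$. In this range each $\omega/\omega_j$ has order zero along $F$, hence is a unit. So for $f\in\cO_{j_0}$, the derivation $\partial_f=df\wedge d(\cdot)/\omega$ maps $\cO_j$ into $\cO_{j+1}$.

Suppose that $a>1$, which is automatic if $F(x)=1$. On initial forms at $w$, the derivation $\partial_x$ acts as $x^{1-a}$ times a nonzero rational vector field on the residue line. Choose a zero of this vector field, and a kernel $g$ with $w(g)\leq22$ whose pole points in another direction. The successive derivatives of the reduction of $g$ are nonzero and vanish at the chosen point, so they are nonconstant. Hence $w(\partial_x^k(xg))\leq23-k/2$. By \eqref{gal} this value is nonnegative for $k\leq T$, a contradiction if $T>46$.

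Suppose now that $w$ is the fork and $a=1$. Put $u=\sqrt x$ and $\zeta=y/u$. The Galois involution changes the signs of both. We have $\omega=df\wedge dg$, where $f$ and $g$ have order $1$ along $F$ and independent initial forms $\bar f,\bar g$. Up to sign, $\partial_f$ and $\partial_g$ act on initial forms as the two partial derivatives. Since they lower orders by one, every element of $\cO_{j_0}$ of order less than $T$ has an initial form that is a polynomial in $\bar f,\bar g$.

In particular $u^2$ is a quadratic form in $\bar f,\bar g$. It is not a square, since $u$ is not invariant. So we may assume $\bar f=u\phi(\zeta)$ and $\bar g=u/\phi(\zeta)$, with $\phi$ odd. Let $y_1$ be an algebraic point of a nearby hole in the direction $\zeta=1$. For a suitable bounded $b$, the trace of $x^bu/(y-y_1)$ lies in $\cO_{j_0}$, and its initial form is a multiple of $u^{2b}/(\zeta^2-1)$. Hence $1/(\zeta^2-1)$ is a Laurent polynomial in $\phi^2$. This forces $\phi^2$ to have degree one in $\zeta^2$, so it is a multiple of $\zeta^{\pm2}$ because $\phi$ is odd. That is incompatible with the pole at $\zeta=1$.
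\end{proof}

\begin{proposition}\label{path}
Suppose that $\xi_i$ dominates a point $p$ of a smooth surface $S$. Let $\nu\notin U_i$ be a divisor centered at $p$, and put $A=k_S(\nu)+1$. For $j\geq i+C\log A$, the set $U_j$ contains no exceptional curve of the chain of $\nu$.
\end{proposition}

\begin{proof}
We proceed in rounds that follow the Euclidean algorithm. At the start of a round, our point dominates a point $q$ of the chain. Choose coordinates at $q$ with $\nu(x)=m:=m_q(\nu)$ and with $b=\nu(y)/\nu(x)$ maximal. Let $\gamma$ join the point $(0,0)$ to $\nu$, and let $\Lambda\geq2$ be an upper bound for $a$ on $\gamma\cap V$. In the first round we can take $\Lambda=A$.

By Lemmas~\ref{dist} and~\ref{half}, after $C\log\Lambda$ steps we have $M\leq7$, and hence $a\leq9$ on $\gamma\cap V$. By Lemma~\ref{remove}, after $C$ more steps the points $(0,1),\dots,(0,\lfloor b\rfloor)$ have been removed. They are the exceptional curves of the next $\lfloor b\rfloor$ points of the chain. If $b$ is an integer, or if our point now dominates a point off the chain, we are done.

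Otherwise it dominates the next point of the chain. This point has coordinates $x'=y/x^{\lfloor b\rfloor}$ and $x$, and multiplicity $m'=\nu(x')<m$. The new segment consists of two parts. The first is made of monomial valuations with $w(x)\leq(m/m')w(x')$, on which the form $dx\wedge dx'$ gives $a\leq1+m/m'$. The second is a part of $\gamma$, on which $w(x)=(m/m')w(x')$. So we can take $\Lambda'=9m/m'$.

The multiplicity is at least halved in any two consecutive rounds, and it starts below $A$. Hence $\sum\log\Lambda\leq C\log A$.
\end{proof}

\section{Base points of polar curves}\label{s:base}

In this section $\xi_i$ dominates a point $p$ of a smooth surface. A \emph{characteristic divisor} of a divisor $F$ centered at $p$ is the exceptional curve of a satellite point of its chain that is followed by a free point. We show that Nash transforms create no new ones.

\begin{proposition}\label{closure}
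Every characteristic divisor of a curve through $\xi_{i+1}$ contracted to $p$ is a characteristic divisor of a curve through $\xi_i$ contracted to $p$.
\end{proposition}

It suffices to consider a Nash divisor $F$ at $\xi_i$. Let $r$ be a characteristic divisor of $F$, and let $q\in r$ be the next point of its chain. If $r\notin U_i$, then $\xi_i$ dominates $q$. Being singular, $\xi_i$ lies on a curve contracted to $q$, and we are done. So assume that $r\in U_i$ and that no curve through $\xi_i$ is centered at a free point of $r$. We must show that $\cN_i$ has no base point at the free points of $r$.

\subsection{Monomials and traces}
Take coordinates at $p$ with $x$ generic. After replacing $\K$ by the field of definition of a component of $V_i$, we may assume that $V=V_i$ is connected. One hole contains $\infty$; we call it the \emph{outer} hole.

Write a type $2$ point as $(y_0,q)$ with $y_0$ of minimal degree, and put $L=\K(y_0)=\C((s))$ and $z=y-y_0$. The \emph{index} of the point is the denominator of $q/v(s)$, and the point is \emph{ramified} if its index exceeds $1$. The directions containing neither $y_0$ nor $\infty$ are \emph{generic}. Satellite points create exactly the ramified divisors, and the free points of such a divisor are the orbits of its generic directions. The \emph{level} of a point is its number of characteristic divisors.

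Let $r$ be ramified, and let $\cF$ be a $\C$-vector space of functions with positive value at $r$ and no pole in its generic directions. Expand them as series in $s$ and $z$. At a free point of $r=\{u=0\}$, each monomial is a unit times a power of $u$, and $\dlog s,\dlog z$ is a basis of logarithmic forms.

We say that $\cF$ is \emph{clean} at $r$ if, at every free point, the forms $df\wedge dg$ with $f,g\in\cF$ generate the same module as some $u^k\dlog s\wedge\dlog z$. A $2$-form is \emph{pure} if its initial term in this basis is a monomial. An element of $\cF$ is \emph{minimal} if its value at $r$ is minimal. If $t$ is minimal with monomial initial form, then the forms $dt\wedge df$ already generate this module.

We will prove the following statement for the maximal ideal $\cO$ of the ring of any connected Galois-stable domain $V$ with an outer hole.

\smallskip\noindent
$(*)$ \emph{If $r\in V$ is ramified and has no hole in a generic direction, then $\cO$ is clean at $r$ and has a minimal element with monomial initial form.}
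\smallskip

We first describe the functions supplied by holes. Let $v\in V$ be a type $2$ point of index $e\geq1$. Normalize its valuation so that its values on monomials form $\mathbb Z$, and call this value the \emph{degree}. Let $W$ be the monomial of degree $0$ with $z$-exponent $e$.

Consider a nonempty set of holes in generic directions at $v$, together with their conjugates. Let $\cM$ be the space of invariant sums of bounded principal parts at these holes. Let $\varepsilon\geq1$ be the distance from $v$ to the nearest of them, measured in degree units and rounded up, and let $W=\lambda$ be its direction. Every element of $\cM$ has degree at least $\varepsilon$. Moreover, for each $a\geq\varepsilon$ there is $\varphi_a\in\cM$ with initial form
\begin{equation}\label{phi}
\mu_a/(1-W/\lambda)
\end{equation}
at $v$, where $\mu_a$ is the monomial of degree $a$ with $z$-exponent in $[0,e)$. Indeed, take the trace of $h/(y-y_1)$, where $y_1$ is an algebraic point of the nearest hole and $h$ is the appropriate power of $s^{1/e}$. The conjugates over $L$ give \eqref{phi}, and the others contribute terms of higher degree.

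\subsection{Adding holes along a ray}
Let $r=(y_0,q)$ be ramified, and let $v=(y_0,q')$ be another point with the same field $L$. There are two cases.

If $q'<q$, the elements of $\cM$ expand at $r$ with $z$-exponents $k\geq0$. We call $k$ the \emph{height} of a monomial. If $q'>q$, we take $\K=L$ in the definition of $\cM$. The exponents are then at most $-1$, the height is $-1-k$, and we replace $W$ by $W^{-1}$.

In both cases, after rescaling, $\varphi_a$ has the form \eqref{phi} with $\mu_a$ of height in $[0,e)$. The elements of $\cM$ are supported in the set
\[
\cR=\{\mu_aW^j: a\geq\varepsilon,\ j\geq0\}.
\]
The value of a monomial at $r$ is a strictly increasing function of its degree and of its height. We call a series \emph{tidy} if it equals $\mu(1+\eta)$, where $\mu$ is a monomial, and the monomials of $\eta$ are nonconstant, have nonnegative degree, and do not lower heights under multiplication.

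\begin{lemma}\label{ray}
Let $\cF^\flat$ be zero, or a space that is clean at $r$ and has a tidy minimal element $t^\flat$ with monomial initial form at $v$. Then $\cF^\flat+\cM$ is clean at $r$ and has a tidy minimal element.
\end{lemma}

\begin{proof}
By subtracting a convergent combination of the $\varphi_{a'}$ with $a'>a$, we may assume that $\varphi_a$ contains no other $\mu_{a'}$. Then $\varphi_a$ is tidy, and some $\varphi_a$ is minimal in $\cM$. Let $t=\mu(1+\eta)$ be $t^\flat$ if $t^\flat$ is minimal in $\cF^\flat+\cM$, and a minimal $\varphi_a$ otherwise. Call a monomial \emph{dependent} if it is a rational power of $\mu$.

If $t=\varphi_\varepsilon$, replace $\cM$ by the subspace of elements that do not contain $\mu_\varepsilon$. Also remove from $\cR$ the monomials of degree $\varepsilon$ below the first one that occurs in this subspace. In all cases $\cR$ is stable under multiplication by the monomials of $\eta$.

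Let $\pi$ be the least value at $r$ of an independent monomial of $\cR$. Suppose that $f$ is supported in $\cR$. Then all terms of $\dlog t\wedge df$ have value at least $\pi$, and those of value $\pi$ are independent monomials of $\cR$. Indeed, an independent monomial of $f$ contributes itself and terms of larger value. A dependent one contributes only its products with independent monomials coming from $\eta$.

Among the independent monomials of $\cR$ of value $\pi$, let $\chi$ have the largest degree $a$. We claim that $\chi$ occurs in $\dlog t\wedge df$ for some $f\in\cM$ of degree $a$. This form is then pure of value $\pi$, since it has no term of lower degree. There are three cases.
\begin{enumerate}
\item Suppose $t=\varphi_\varepsilon$ and $a=\varepsilon$. Take $f$ whose part of degree $\varepsilon$ begins with $\chi$.
\item Suppose $\chi=\mu_a$. Take $f=\varphi_a$.
\item Otherwise $\mu_a$ is dependent and $\chi=\mu_aW$. We cannot have $t=\varphi_a$. Indeed, we would then have $a>\varepsilon$, and $\mu_{a-1}$ would be either independent and smaller than $\chi$, or dependent and smaller than $t$. Take $f=\varphi_a$. By \eqref{phi}, the coefficient of $\chi$ is nonzero, both when $t=t^\flat$ and when $t=\varphi_{a'}$ with $a'\neq a$.
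\end{enumerate}

It remains to consider the forms $dt\wedge df$ with $f\in\cF^\flat$. If $t=t^\flat$, they generate a monomial module by hypothesis. If $t$ and $t^\flat$ have independent initial monomials, the pure form $dt\wedge dt^\flat$ generates them.

Otherwise the initial monomial of $t^\flat$ is dependent and of higher degree than $\mu$. So $t^\flat$ is supported in $\cR$, and $\dlog t\wedge dt^\flat$ has value at least $\pi$. Since $\cF^\flat$ is clean, at each free point its differentials are generated by $dt^\flat$ and a form $u^k\vartheta$, where $\dlog t^\flat,\vartheta$ is a logarithmic basis. As $\dlog t,\vartheta$ is also a basis, $dt\wedge u^k\vartheta$ generates a monomial module.
\end{proof}

A series that is tidy for $v$ has a monomial initial form at every point between $v$ and $r$, and is tidy for that point. So Lemma~\ref{ray} can be applied repeatedly as $v$ moves towards $r$.

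\subsection{Proof of $(*)$}
We argue by induction on the level of $r=(y_0,q)$. At level zero, let $\mathbf D$ be the complement of the outer hole. Otherwise, let $\mathbf D$ be the generic direction containing $r$ at its last characteristic divisor $v$.

\smallskip\noindent\emph{Step 1: functions without poles in $\mathbf D$.}
Let $\cO^0\subset\cO$ consist of the functions with no principal part in $\mathbf D$ or its conjugates. We show that $\cO^0$ is clean at $r$, with a minimal element that is a monomial times a unit on $\mathbf D$. At level zero $\cO^0$ is spanned by monomials, and this is clear.

At positive level, write $\cO^0=\cO^\flat+\cM$. Here $\cO^\flat$ has no pole in any generic direction of $v$, and $\cM$ comes from the remaining holes in these directions. By induction $\cO^\flat$ is clean at $v$, with a minimal element $t^\flat$ having a monomial initial form. We claim that some Jacobian of least degree vanishes at most to order one at the point $\mathbf D$ of the curve $v$. This is clear if $\cM=0$, so assume $\cM\neq0$.

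Suppose first that $t^\flat$ has degree at most $\varepsilon$, and put $t=t^\flat$. The least degree is attained by a Jacobian of $\cO^\flat$, or by $dt\wedge d\varphi_\varepsilon$. By \eqref{phi}, the initial form of the latter is a monomial times a nonzero linear function of $W$, divided by $(1-W/\lambda)^2$. So the claim holds.

Otherwise put $t=\varphi_\varepsilon$. If the initial forms of degree $\varepsilon$ in $\cM$ are all proportional, the least degree is attained by $dt\wedge d\varphi_{\varepsilon+1}$, which has the same shape. If they are not, note that their space is stable under partial fractions and under lowering the order of a pole. For the latter, multiply a principal part by a linear function bounded on the disc of $v$, and drop the constant term. So this space contains some $\bar f=\mu_\varepsilon/(W-\lambda')$ with $\lambda'\neq\lambda$, or $\bar f=\mu_\varepsilon/(W-\lambda)^2$. The ratio of $\bar f$ to the initial form of $t$ has degree one in $W$. Hence $dt\wedge df$ has least degree and does not vanish at $\mathbf D$. This proves the claim.

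In all cases $t$ is a power of $s$ times a unit on $\mathbf D$, and it divides every element of $\cO^0$. By the claim and Weierstrass preparation, the Jacobians of $\cO^0$ generate on $\mathbf D$ a power of $s$ times one of the ideals $(1)$, $(g)$ or $(g,s^d)$, where $g=(z-h(s))/s^j$ and $h\in L$. Since $r$ is ramified, $g$ has a monomial initial form at $r$. So $\cO^0$ is clean at $r$.

\smallskip\noindent\emph{Step 2: holes outside the disc of $r$.}
Each hole in $\mathbf D$ outside the closed disc of $r$ branches off at a point $(y_0,q')$ with $q'<q$. Add these holes by Lemma~\ref{ray}, in increasing order of $q'$. We obtain a space $\cO^+$ that is clean at $r$. It has a minimal element $t^+$ whose initial monomial has nonnegative $z$-exponent.

\smallskip\noindent\emph{Step 3: holes inside the disc of $r$.}
If there is none, we are done. Otherwise rescale $z$ so that $r(s)=1$ and $r(z)=\varrho\in(0,1)$. Let $\cU$ be the space of $L$-rational sums of bounded principal parts at these holes. Then $\cO=\cO^++\Tr\cU$, where $\Tr=\Tr_{L/\K}$.

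We apply Lemma~\ref{ray} in decreasing order of $q'$. If some hole is a disc $v(z)\geq q'$ with $q'\leq1$, start from its principal parts, which are spanned by monomials. Otherwise start from zero. In that case, first move $y_0$ so that all holes in the disc $v(z)\geq1$ lie in generic directions at its boundary point, and treat them together. We find that $\cU$ is clean at $r$, with a minimal element $t$ whose initial monomial has negative $z$-exponent.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $b$ be the least integer that is at least the valuative radius of some hole of Step~3. Every $g\in\cU$ has $\ord_sg\geq b$. Taking traces over $L$ shows that $s^a/z$ is the initial form of an element of $\cU$ for every $a\geq b$. The other conjugates of the disc of $r$ are at distance at least $1$ in the coordinate $z$, so
\begin{equation}\label{far}
r(\Tr g-g)\geq\ord_sg .
\end{equation}
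The initial monomials of $t^+$ and $t$ are independent, so $dt^+\wedge d\Tr t$ is pure. If $r(t^+)\leq r(t)$, this proves $(*)$.

Otherwise $\Tr t$ is minimal in $\cO$. It then suffices to show that the forms $d\Tr t\wedge d\Tr g$ generate the same module as the forms $dt\wedge dg$, for $g\in\cU$. Let $\kappa$ be the least value of the latter, in the logarithmic basis. By \eqref{far}, the difference between corresponding forms has value at least
\begin{equation}\label{err}
\min\big(r(t)+\ord_sg,\ r(g)+\ord_st\big).
\end{equation}

If the initial monomial of $t$ is not $s^b/z$, then it is independent of $s^b/z$, by minimality. So $\kappa\leq r(t)+b-\varrho$, which is smaller than \eqref{err}, and we are done.

Suppose that it is $s^b/z$. Subtracting a multiple of $t$, we may assume that $g$ does not contain this monomial. Then $\ord_sg\geq b+1$, by the minimality of $t$. The element with initial form $s^{b+1}/z$ gives a pure form of value $\pi=r(t)+b+1-\varrho\geq\kappa$, and by \eqref{err} this form remains pure after taking traces. If $r(g)\geq b+1-2\varrho$, then \eqref{err} is at least $\pi$. If $r(g)<b+1-2\varrho$, then the initial form of $g$ contains no power of $s^b/z$. In that case $dt\wedge dg$ has value $r(t)+r(g)$, which is smaller than \eqref{err}.

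So if $\kappa<\pi$, the initial terms of value $\kappa$ are unchanged by taking traces. If $\kappa=\pi$, the pure form generates both modules. This proves $(*)$, and with it Proposition~\ref{closure}.\qed

\section{Proof of Theorem~\ref{A}}\label{s:proof}

In this section we reduce to toric singularities and prove the results of the introduction. The toric case is due to Grigoriev and Milman \cite{GM}; we include a short argument.

\begin{lemma}\label{toric}
A toric surface singularity whose cone has determinant $\Delta$ is resolved by at most $\log_2\Delta+1$ normalized Nash transforms.
\end{lemma}

\begin{proof}
Let $u_0,\dots,u_{k+1}$ be the minimal generators of the dual cone, with $u_{j-1}+u_{j+1}=b_ju_j$. Put $B=\max b_j\leq\Delta$. By \cite{GS}, the normalized Nash transform is defined by the Newton polygon of the points $u_j+u_{j+1}$.

In the basis $u_j,u_{j+1}$, the new dual cone at an interior vertex is spanned by $(b_j,-2)$ and $(-2,b_{j+1})$. At the first vertex it is spanned by $(1,0)$ and $(-2,b_1)$, and the last vertex is symmetric. Subdivide these cones by those of the vectors
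\[
(\lceil b_j/2\rceil,-1),\quad(1,0),\quad(0,1),\quad(-1,\lceil b_{j+1}/2\rceil)
\]
that they contain. The subdivision is unimodular, and it shows that the new value of $B$ is at most $\max(2,\lceil B/2\rceil)$. If $B=2$, only the two end vertices occur, and their cones are smooth.
\end{proof}

\begin{proposition}\label{end}
Suppose that $\xi_i$ dominates a point $p$ of a smooth surface $S$. Suppose also that, for all $j\geq i$, the curves through $\xi_j$ contracted to $p$ have discrepancy at most $C^jB$ over $S$, where $B\geq2$. Then $n\leq C(i+\log B)$.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the union of the chains of the curves through $\xi_i$ contracted to $p$. Choose $F\in U_n$ that is not the exceptional curve of a point of $\mathcal K$, and let $p'$ be the first point of its chain outside $\mathcal K$. The preceding points belong to the chain of a single one of these curves. By Proposition~\ref{path}, some $\xi_{i'}$ with $i'\leq C(i+\log B)$ dominates $p'$.

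By Proposition~\ref{closure}, for $j\geq i'$, the chain of a curve through $\xi_j$ contracted to $p'$ contains, from $p'$ on, no satellite point followed by a free point. If $p'$ is a satellite point, all these curves are monomial valuations, so $\xi_{i'}$ is toric.

Suppose that $p'$ is free, and let $x=0$ be the exceptional curve through it. Then all holes of $V_j$ have centers in $\K$, for $j\geq i'$. We claim that $\cN_j$ has no base point in a direction without holes at any $w\in V_j$ corresponding to a divisor of multiplicity $1$ in $x$. Indeed, $x$ is minimal at $w$, and the relative differential of any function has integral value at least $d_j(w)$. The value $\lceil d_j(w)\rceil$ is attained by a bounded M\"obius function defined over $\K$, whose differential has no zero. This proves the claim.

Now repeat the first paragraph with $p'$ and $i'$. Some $\xi_{i''}$ with $i''\leq C(i+\log B)$ dominates a point $p''$ at which no curve through $\xi_{i'}$ is centered. If $p''$ is a satellite point, then $\xi_{i''}$ is toric as before.

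Suppose that $p''$ is a free point of a curve $E$. Since $\xi_{i''}$ is singular, there is a first $j\geq i'$ such that a Nash divisor at $\xi_j$ through $\xi_{j+1}$ is centered at $p''$. The restriction on chains gives $E(x)=1$. Also $E\in U_j$, since otherwise $\xi_j$ would dominate $p''$ and be smooth. So $p''$ is a base point of $\cN_j$, which contradicts the claim.

We have reached a toric singularity whose determinant is at most $(C^{i''}B+1)^2$, where $i''=i'$ in the first case. Lemma~\ref{toric} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Apply Proposition~\ref{duval}. If we reach a singularity $D_k$, let $\gamma$ join its two holes. By Lemmas~\ref{half} and~\ref{remove}, the fork is removed after $C\log k$ further steps. So for some $i\leq C\log^2(c+1)\log(\ell+2)$, the point $\xi_i$ dominates either a point of $Y$ or a singularity $A_k$ obtained by contracting a string of $Y$.

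In the first case put $S=Y$. In the second, the germ of $Y$ along the string is obtained from a smooth germ $S$ by blowing up $k+1$ successive points on a smooth curve. The divisor $K_{Y/S}$ has normal crossings and coefficients at most $k+1$, so $k_S+1\leq(2k+3)(k_Y+1)$. In both cases Proposition~\ref{growth} shows that Proposition~\ref{end} applies with $B=(c+1)^C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
The minimal resolution of the normalized blowup of $I$ is obtained by blowing up the base points of $I$. The squares of their multiplicities add up to $e$. So each singular point has $c\leq2e$, and the relative canonical divisor over $S=\C^2$ has coefficients at most $e$. By Proposition~\ref{growth}, Proposition~\ref{end} applies with $i=0$ and $B=(e+1)^C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
For a hypersurface, the cycle $Z_0$ of Section~\ref{s:growth} is that of the Jacobian ideal. By \cite{Tei}, $-Z_0^2=\mu+\mu'\leq2\mu$, where $\mu'$ is the Milnor number of a generic plane section. Both $Z_0$ and the pullback of $\Phi$ are antinef, and $Z_0\geq\Phi$. Hence $-K^2\leq-Z_0^2\leq2\mu$.

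Laufer's formula \cite{Lau} reads $\mu=12p_g+K^2+\rho-b_1(E)$, where $E=\bigcup E_v$. Since $b_1(E)\leq2p_g$, we get $\rho\leq3\mu$, and so $c\leq5\mu$. On a normal surface of degree $d$ in $\mathbb P^3$ we have $\mu\leq(d-1)^3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cc}]
The link determines $c$ and the graph of $Y_0$, and Theorem~\ref{A} bounds the number of steps. At each singular point, Proposition~\ref{growth} bounds the number of Nash divisors and the lengths of their chains. It therefore also bounds the number of singular points at the next step. So the resolution in question is obtained from $Y_0$ by a bounded number of blowups.
\end{proof}

\section{An example}

The singularity $A_{2^k-1}$ occurs on the blowup of the ideal $(x,y^{2^k})$, which has multiplicity $e=2^k$. Its dual cone has a single coefficient $b_1=2^k$. By the proof of Lemma~\ref{toric}, its normalized Nash transform has two singular points of type $A_{2^{k-1}-1}$ when $k\geq2$, and is smooth when $k=1$. Hence $N=k=\log_2e$, and Theorem~\ref{D} is optimal up to the constant. A point blowup only turns $A_j$ into $A_{j-2}$, so Zariski's procedure takes $2^{k-1}$ steps on the same germ.

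\end{document}
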